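\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\para}[1]{\par\medskip\refstepcounter{equation}%
  \noindent{\bf (\theequation) #1.} }
\newenvironment{stmt}[1]{\para{#1}\itshape}{\par\medskip}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\fp}{\hfill$\square$\par\medskip}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\co}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Gr}{Gr}
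\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\noindent{\LARGE\bf Positivity of Hochster's theta pairing}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

This paper determines a sign.

The sign is that of the {\em theta pairing}, introduced by Hochster in
1981 \cite{hoch}. Over a local hypersurface with an isolated
singularity, the modules $\Tor_i(M,M')$ eventually have finite length
and period two, and $\theta(M,M')$ is the even length minus the odd one.
Moore, Piepmeyer, Spiroff and Walker \cite[Conj.~3.6]{mpsw} conjectured
that $(-1)^k\theta$ is positive semidefinite when the hypersurface has
dimension $2k-1$. Dao and Kurano \cite[Conj.~3.1(5)]{dk} posed the
conjecture with no restriction on the characteristic or the
ramification. It was proved for graded rings of characteristic 0 in
\cite{mpsw}, in dimension three in \cite{dk}, and over the complex
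numbers by Brown and Walker \cite{bw}. Celikbas and Walker \cite{cw}
showed how to pass to characteristic $p$ for modules that lift suitably.
Beyond dimension three these results all rest on Hodge theory, and in
characteristic $p$ even the graded case was tied in \cite{mpsw} to
Grothendieck's Hodge standard conjecture. We prove the conjecture in
every characteristic, including ramified mixed characteristic.

What determines the sign is Deligne's hard Lefschetz theorem. That
theorem says only that certain numbers are nonzero. But projective
bundles allow those numbers to be added and multiplied, and this is
enough to give them signs. The outcome is a real substitute for Hodge
theory on projective varieties over any algebraically closed field. To
bring it to bear on a local ring, we express $2\theta$ as an
intersection number on the closed fiber of a blow-up, and prove an index
theorem for such fibers. Only the fiber has to be defined over a field,
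so mixed characteristic is no obstacle.

\para{Outline of the paper}
Section \ref{review} collects the results on Lefschetz operators and on
real characters that will be quoted. Section \ref{theta} recalls the
theta pairing and states the main theorem.

Sections \ref{slopes} and \ref{real} leave local rings aside. The first
constructs a homomorphism to $\R$ from a subring of $\Ql$. The second
uses it to attach a real vector space satisfying the Hodge--Riemann
relations to each smooth projective variety.

Section \ref{crossings} glues these spaces along a divisor with normal
crossings, and \S\ref{local} deduces the local index theorem. Section
\ref{graph} returns to the theta pairing and finishes the proof.

\para{Conventions}
The field $\kappa$ is algebraically closed, and $\ell$ is a prime
invertible in it. A {\em variety} is a smooth projective equidimensional
scheme over $\kappa$, and a {\em polarization} is an ample class with
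rational coefficients. Algebraic classes and correspondences also have
rational coefficients. Cohomological degrees are halved, so that a
divisor has degree 1. The bundle $\Pj E$ parametrizes quotient lines,
and $h$ is the hyperplane class of a projective space. Modules are
finitely generated, $\len$ denotes length, and $P[t]$ is the kernel of
$t$ on $P$.

\para{Related work}
Several ideas are borrowed. The classes of \S\ref{real} are a version of
Andr\'e's motivated cycles \cite{andre}. The induction in
\S\ref{crossings} follows the pattern of McMullen \cite{mcm} and of de
Cataldo and Migliorini \cite{dcm}. Index theorems on degenerate fibers,
assuming the standard conjectures for the strata, are due to Bloch,
Gillet and Soul\'e \cite{bgs} and K\"unnemann \cite{kun}. The use of
Artin approximation and alterations to reach a local multiplicity comes
from Gabber's proof of Serre's non-negativity conjecture \cite{ber}. The
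construction of \S\ref{graph} combines Kn\"orrer's functor \cite{kn}
with a variant of MacPherson's graph construction \cite[\S18.1]{ful}.
Over the complex numbers, $\theta$ had already been interpreted
geometrically, as a linking number, by Buchweitz and van Straten
\cite{bvs}.

\section{Review of Lefschetz operators and real characters}\label{review}

\para{Hard Lefschetz}
For a variety $X$ of dimension $n$, put
$H^j(X)=H^{2j}_{\text{\'et}}(X,\Ql(j))$ and $H(X)=\bigoplus H^j(X)$.
Deligne \cite[4.1.1]{del} proved that for a polarization $\omega$,
multiplication by $\omega^{n-i}$ is an isomorphism from
$H^i_{\text{\'et}}$ to $H^{2n-i}_{\text{\'et}}$. Hence $\sltwo$ acts on
cohomology, with $\omega$ raising degrees and an operator $\Lambda$
lowering them. Write $P^j(X)\subset H^j(X)$ for the primitive part, and
$\pi_X$ for the projection of $H(X)$ onto its $\sltwo$-invariants. These
are the primitive classes of middle degree.

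Every primitive class can be moved to the middle degree. For
$x\in P^j(X)$ and $a=n-2j$, set
$$\hat x=\sum_{i=0}^a\omega^ix\,(-h)^{a-i}\in H^{j+a}(X\times\Pj^a).$$
By the Clebsch--Gordan rule, $x\mapsto\hat x$ identifies $P^j(X)$ with
the invariants of $H(X\times\Pj^a)$. Moreover
\begin{equation}\label{hat}
(-1)^{j+a}\int\hat x^2=(a+1)(-1)^j\int x^2\omega^a .
\end{equation}
In particular the invariants of $H(\Pj^e\times\Pj^e)$ are spanned by the
algebraic class $v_e=\hat 1$, and $(-1)^e\int v_e^2=e+1$.

\para{Polarizing operators}
Let $W=W^0\oplus\dots\oplus W^n$ be a finite-dimensional real vector
space, with a nondegenerate symmetric form $Q$ pairing $W^j$ with
$W^{n-j}$. A self-adjoint operator $N$ of degree 1 is {\em polarizing}
if, for all $j\le n/2$, the map $N^{n-2j}:W^j\to W^{n-j}$ is bijective
and $(-1)^jQ(x,N^{n-2j}x)$ is positive definite on
$W^j\cap\ker N^{n-2j+1}$.

Whether or not $N$ is polarizing, it splits $W$ into graded Jordan
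blocks. Say that a block running from degree $a$ to degree $b$ has {\em
level} $a+b-n$, and let $F_i$ be the sum of the blocks of level at most
$i$. This is the monodromy filtration of $N$, renumbered in each degree.
So it is canonical, $F_i$ is orthogonal to $F_{i'}$ when $i+i'<0$, and
an operator of degree 1 commuting with $N$ maps $F_i$ to $F_{i+2}$. Put
$\Gr_i=F_i/F_{i-1}$.

\begin{stmt}{Theorem (Cattani, Kaplan, Schmid)}\label{cks}
Let $N_1,\dots,N_r,\eta$ be commuting self-adjoint operators of degree 1
on $W$, such that every combination of them with strictly positive
coefficients is polarizing. Let $N=\sum a_iN_i$ with all $a_i>0$. Then

{\rm (a)} the filtration $F$ of $N$ is independent of the $a_i$, and
hence preserved by each $N_i$;

{\rm (b)} $\eta^i:\Gr_{-i}\to\Gr_i$ is bijective for all $i\ge0$;

{\rm (c)} $Q$ induces a nondegenerate form on the kernel of
$\eta:\Gr_0\to\Gr_2$, and $N$ is polarizing on this kernel.
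\end{stmt}

This is the Hodge--Tate case of the theory of nilpotent orbits
\cite{ck,cks}. Amini, Huh and Larson \cite{ahl} give an algebraic
treatment. The last result we quote is a special case of the
Kadison--Dubois representation theorem \cite{kriv}, \cite[\S5.4]{mar}.

\begin{stmt}{Theorem (Krivine)}\label{krivine}
Let $\cA$ be a commutative $\Q$-algebra, and let $C\subset\cA$ contain
$\Q_{\ge0}$ and be closed under sums and products. Suppose that
$-1\notin C$, and that for each $\mu\in\cA$ there is an integer $b$ with
$b+\mu\in C$. Then there is a ring homomorphism $\cA\to\R$.
\end{stmt}

\section{The theta pairing}\label{theta}

\para{Definitions}
A {\em local hypersurface} is a Noetherian local ring $R$ whose
completion is $S/(f)$, with $S$ regular local and $f\ne0$. Let $M,M'$ be
$R$-modules having finite projective dimension at every non-maximal
prime. This is automatic if the singularity is isolated. Then
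$$\theta(M,M')=\len\Tor^R_{2e+2}(M,M')-\len\Tor^R_{2e+1}(M,M'),
\qquad e\gg0 .$$
The pairing is symmetric and additive on short exact sequences. It
changes sign when either module is replaced by its syzygy.

\para{Matrix factorizations}
Suppose $R=S/(f)$. By Eisenbud \cite{eis}, a maximal Cohen--Macaulay
module $M$ is the cokernel of a square matrix $A$ over $S$ for which
there is a matrix $B$ with $AB=BA=f$. Its dual $M^*$ is given by the
transposed matrices. Over $R$, the two matrices alternate in a free
resolution of $M$. So, letting them act on a direct sum of copies of
$M'$,
\begin{equation}\label{lengths}
\theta(M,M')=\len(\ker B/\im A)-\len(\ker A/\im B).
\end{equation}
At a prime where $M$ is free, $(A,B)$ is isomorphic to a sum of copies
of $(1,f)$ and $(f,1)$.

\begin{stmt}{Main Theorem}\label{main}
Let $R$ be a local hypersurface of dimension $2k-1$, of any
characteristic, and let $M,M'$ have finite projective dimension at every
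non-maximal prime. Then

{\rm (1)} $(-1)^k\,\theta(M,M)\ge0$;

{\rm (2)} if $M'$ is maximal Cohen--Macaulay,
$\theta(M,M'^*)=(-1)^{k+1}\theta(M,M')$.
\end{stmt}

For an isolated singularity these are parts (5) and (4) of
\cite[Conj.~3.1]{dk} in odd dimension. Modulo free modules, every
element of $G_0(R)$ is the class of a module, so (1) says that
$(-1)^k\theta$ is positive semidefinite on $G_0(R)_\Q$. In particular
$$\theta(M,M')^2\le\theta(M,M)\,\theta(M',M'),$$
and a module with $\theta(M,M)=0$ pairs to zero with every module.

The proof runs along the following chain, in which the arrows are
labelled by sections.
$$\text{hard Lefschetz}
\xrightarrow{\ \ref{slopes}\ }(\ref{eigen})
\xrightarrow{\ \ref{real}\ }(\ref{HR})
\xrightarrow{\ \ref{crossings}\ }(\ref{glue})
\xrightarrow{\ \ref{local}\ }(\ref{index})
\xrightarrow{\ \ref{graph}\ }(\ref{main}).$$

\section{Slopes of families over the line}\label{slopes}

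\para{Slopes}
Let $Y$ be a variety of dimension $2m+1$ with a polarization $L$ and a
smooth morphism to $\Pj^1$, and let $y$ be the class of a fiber. Suppose
that $a\in H^m(Y)$ has nonzero restriction to the fiber over $0$, and
that
$$La=\lambda\,ya .$$
Any $\lambda\in\Ql$ arising in this way is called a {\em slope}.

Taking $Y=\Pj^1$ shows that 1 is a slope. By hard Lefschetz, {\em $0$ is
not a slope}. Positive rational multiples of slopes are slopes. So are
sums of slopes: take the fibered product over $\Pj^1$, with the
polarization $L_1+L_2$ and the class $a_1a_2$.

Let $\Sigma$ be the set of $\mu\in\Ql$ such that $\mu\lambda$ is a slope
whenever $\lambda$ is. It contains $\Q_{>0}$ and is closed under sums
and products. It does not contain $0$, and hence does not contain $-1$.
Put
$$\cA=\{\mu\in\Ql\mid b+\mu\text{ and }b-\mu\text{ lie in }\Sigma
\text{ for some integer }b\}.$$
This is a $\Q$-algebra, because
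$2(b^2\pm\mu\mu')=(b+\mu)(b\pm\mu')+(b-\mu)(b\mp\mu')$. Theorem
\ref{krivine} applies with $C=(\Sigma\cap\cA)\cup\{0\}$. Fix, once and
for all, a ring homomorphism
$$\nu:\cA\longrightarrow\R .$$

\para{Some operators}
To make use of $\nu$ we need a supply of elements of $\cA$. Let
$(X,\omega)$ be a polarized variety, and let
$V=H(X\times\Pj^s)=H(X)[\zeta]/(\zeta^{s+1})$, with the Lefschetz
operator $N=\omega+\zeta$. For $c\in H^j(X)$ with $1\le j\le s$, define
an $H(X)$-linear operator of degree 0 on $V$ by
$$\Theta_c(\zeta^s)=c\,\zeta^{s-j},\qquad
\Theta_c(\zeta^i)=0\quad(i<s).$$
Any operator $\Theta$ of degree 0 can be written as
\begin{equation}\label{natural}
\Theta=\Theta^\natural+[N,\Xi],
\end{equation}
where $\Theta^\natural$ is its $\sltwo$-invariant part and $\Xi$ has
degree $-1$. Indeed, in a nontrivial irreducible representation, a
vector of weight zero lies in the image of the raising operator.

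\begin{stmt}{Proposition}\label{eigen}
Let $c_1,\dots,c_e$ be homogeneous algebraic classes of positive degrees
$j_1,\dots,j_e$ on $X$. There is an $s\ge\max j_i$ such that, for every
rational combination $\Theta$ of the $\Theta_{c_i}$, the eigenvalues of
$\Theta^\natural$ lie in $\cA$.
\end{stmt}

\pf Choose $\beta_i\in K_0(X)$ with $\ch\beta_i$ a positive multiple of
$c_i$. Every element of $K_0(X)$ becomes the class of a vector bundle
after adding a large trivial bundle. To see this for $-[G]$, write $G$
as a quotient of a sum of copies of $\co(-d)$, and embed $\co(-d)$ as a
subbundle of a trivial bundle. So for large $r$ there are bundles
$E_i^\pm$ of class $r\pm\beta_i$. Put $s+1=2re$, and choose $q$ such
that all $E_i^\pm$ become nef when twisted by $(q-1)\omega$.

Fix integers $b_i=b_i^+-b_i^-$ with $b_i^\pm\ge0$. Let $\lambda$ be any
slope, given by $(Y,L,a)$. After scaling, $L$ is a line bundle. Write
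$x$ for its class, so that $xa=\lambda ya$ and $x^2a=0$. On $X\times Y$
form the bundle
$$E=\bigoplus_i\big(E_i^+\boxtimes L^{b_i^+}\big)\oplus
\big(E_i^-\boxtimes L^{b_i^-}\big).$$
For a rational number $b_0$ independent of $Y$,
$$e^{-b_0x}\ch E\equiv(s+1)+x\sum b_i\ch\beta_i\pmod{x^2}.$$
Let $\xi=c_1(\co_{\Pj E}(1))$ and $\zeta=(\xi-b_0x)/q$. By Newton's
identities, the relation defining the cohomology of $\Pj E$ is
$$\zeta^{s+1}\equiv x\sum_ib_iq_i\,c_i\,\zeta^{s-j_i}\pmod{x^2},$$
where the $q_i$ are nonzero rationals independent of $Y$ and of the
$b_i$. Put $\Theta=\sum b_iq_i\Theta_{c_i}$. Lift elements of $V$ to
polynomials of degree at most $s$ in $\zeta$, and multiply by $a$. This
maps $V\oplus xV$ to $H(\Pj E)$, and intertwines $N+x\Theta$ with
multiplication by $\omega+\zeta$.

Now let $\mu$ be an eigenvalue of $\Theta^\natural$. It has a primitive
eigenvector $z$, say of degree $j$. With $J=\dim X+s-2j$, the class
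$\hat z$ on $X\times\Pj^s\times\Pj^J$ is killed by $N+h$. By
(\ref{natural}),
$$(N+x\Theta)(1-x\Xi)\equiv(1-x\Xi)(N+x\Theta^\natural)\pmod{x^2}.$$
So on $Y'=\Pj E\times\Pj^J$ the class $a'=a\,(1-x\Xi)\hat z$ satisfies
$(\omega+\zeta+h)a'=\mu xa'$.

The class $\xi+(q-1)\omega$ is nef, and relatively ample over
$X\times Y$. Hence $L'=\omega+\zeta+h+bx$ is ample on $Y'$ for
$b=1+b_0/q$, and
$$L'a'=(b+\mu)\lambda\,ya' .$$
The degree of $a'$ is $m+j+J$, and $\dim Y'=2(m+j+J)+1$. On the fiber
over $0$ the class $xa$ vanishes, so $a'$ restricts to $a\hat z$, which
is nonzero by the K\"unneth and projective bundle formulas. Thus
$(b+\mu)\lambda$ is a slope.

Since $b$ does not depend on $\lambda$, we have $b+\mu\in\Sigma$.
Exchanging $b_i^+$ with $b_i^-$ gives $b-\mu\in\Sigma$, so $\mu\in\cA$.
Finally, every rational combination of the $\Theta_{c_i}$ is a rational
multiple of one of the operators just treated. \fp

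\section{Hodge--Riemann relations over any field}\label{real}

Call an operator on a finite-dimensional $\Ql$-vector space {\em real}
if its characteristic polynomial has coefficients in $\cA$, and has only
real roots after $\nu$ is applied. An operator with all its eigenvalues
in $\cA$ is real. The next three lemmas enlarge the supply of real
operators until it forces a form to be positive.

\begin{stmt}{Lemma}\label{compress}
Let $\Gamma_0,\Gamma$ be operators on $U\oplus U'$. Suppose that
$\Gamma_0$ vanishes on $U$, and preserves $U'$ with nonzero rational
determinant there. If $b\Gamma_0+\Gamma$ is real for all $b\in\Q$, then
so is the block $\Gamma_U:U\to U$ of $\Gamma$.
\end{stmt}

\pf The determinant $\det(z-b\Gamma_0-\Gamma)$ is a polynomial in $b$
and $z$, with coefficients in $\cA$ by interpolation. Its leading
coefficient in $b$ is a nonzero rational multiple of $\det(z-\Gamma_U)$.
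Apply $\nu$, divide by $b^{\dim U'}$ and let $b\to\infty$. By Hurwitz's
theorem the limit has only real roots. \fp

\begin{stmt}{Lemma}\label{forms}
Let $(X,\omega)$ have dimension $n>2k$, and let $c\in H^{n-2k}(X)$ be
algebraic. Then the operator $S_c$ on $P^k(X)$ defined by
$\int(S_ca)\,b\,\omega^{n-2k}=\int abc$ is real.
\end{stmt}

\pf Apply Proposition \ref{eigen} to $\omega$ and $c$, and restrict the
operators to $P^k(X\times\Pj^s)$, which contains $U=P^k(X)$.

We have $\Theta_\omega=\omega\otimes\phi$, where $\phi$ takes $\zeta^s$
to $\zeta^{s-1}$ and kills the other powers. The trace of $\phi\zeta$ is
1, so $\phi$ has a nonzero component in the adjoint representation.
Hence $\Theta_\omega^\natural$ is a nonzero rational multiple of
$C_{X\times\Pj^s}-C_X-C_{\Pj^s}$, where $C$ denotes the Casimir
operator. On $P^k(X\times\Pj^s)$ the first and third terms are rational
scalars. The second is diagonalizable with rational eigenvalues, and $U$
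is one of its eigenspaces. By Lemma \ref{compress}, the orthogonal
compression of $\Theta_c^\natural$ to $U$ is real.

It remains to compute this compression. Let $a,b\in U$ and $J=n+s-2k$.
Then
$$(J+1)\int b\,N^J\Theta_c^\natural a
=\sum_{i=0}^J\int b\,N^{J-i}\Theta_cN^ia=\int_Xabc .$$
The first equality holds because the contribution of $[N,\Xi]$
telescopes to zero, and the second because only the term $i=s$ survives.
Since $\int b\,N^Ja=\binom Js\int_Xab\,\omega^{n-2k}$, the compression
is a positive rational multiple of $S_c$. \fp

\begin{stmt}{Lemma}\label{blocks}
Let $X_1,\dots,X_m$ be connected polarized varieties of dimension $2k$,
where $k\ge1$ and $m\ge2$, and let $U=\bigoplus P^k(X_i)$. There are
positive rationals $q_i$ with the following property. Let $\Gamma$ be an
operator on $U$, self-adjoint for
$$(a,b)=(-1)^k\sum q_i\int a_ib_i,$$
whose diagonal blocks are rational scalars and whose other blocks have
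the form $\pi_{X_j}\circ u$ with $u$ an algebraic correspondence. Then
$\Gamma$ is real.
\end{stmt}

\pf Let $X=\prod X_i$, with $\omega=\sum\omega_i$, and put $J=2k(m-1)$.
Pulling back embeds $U$ in $P^k(X)$. On $U$ the form $\int ab\,\omega^J$
equals $\sum q_i\int a_ib_i$ for certain positive rationals $q_i$.

We first show that $U$ is an eigenspace of $S_{c_0}$, where
$c_0=\omega^{J-2}\sum\omega_i^2$. By the Lefschetz decomposition,
$2J(J-1)S_{c_0}$ is the compression to $P^k(X)$ of
$$D=\sum_i[\Lambda,[\Lambda,\omega_i^2]].$$
Decompose the cohomology of each $X_i$, odd part included, into
irreducible representations of $\sltwo$. Each tensor product of these is
preserved by $D$ and $S_{c_0}$. It has a rational structure, with a
positive definite form for which $D$ is self-adjoint and the primitive
projection is orthogonal.

On a vector of weight $-w_i$ in the representation of highest weight
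$d_i$, the $i$th term of $D$ acts by $3w_i^2-d_i(d_i+2)$. In $H^k(X)$ we
have $0\le w_i\le d_i\le2k$ and $\sum w_i=J$. So the eigenvalues of $D$
there satisfy
$$\sum\big(3w_i^2-d_i(d_i+2)\big)\le\sum(2w_i^2-2w_i)\le(4k-2)J .$$
Equality holds throughout exactly when $w_i=d_i=0$ for one $i$ and
$w_i=d_i=2k$ for the others. The top eigenspace of $D$ is therefore $U$,
and the same follows for its compression. Thus $S_{c_0}$ is
diagonalizable, has a rational characteristic polynomial, and has $U$ as
the eigenspace for a rational eigenvalue.

By Lemmas \ref{compress} and \ref{forms}, the orthogonal compression of
every $S_c$ to $U$ is now real. If $c$ is the product of the point
classes of all the factors but $X_i$, then $\int abc=\int a_ib_i$ on
$U$. If $c$ is an algebraic class $u\in H^{2k}(X_i\times X_j)$ times the
point classes of the remaining factors, then $\int abc$ is
$\int u\,(a_ib_j+b_ia_j)$ plus rational multiples of $\int a_ib_i$ and
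$\int a_jb_j$. The form $(\Gamma a,b)$ is a rational combination of
these. \fp

\para{Motivated classes}
Starting from $1\in H(\mathrm{point})$, apply any finite sequence of
algebraic correspondences and projections $\pi_Z$, where the $Z$ are
connected polarized varieties. Call the rational span of the resulting
classes in $H(X)$ the space of {\em motivated} classes. It is graded,
and contains the algebraic classes.

The primitive components of a motivated class $x\in H^{j+i}(X)$ are
motivated. Indeed, let $\omega^ix_j$ be its component in
$\omega^iP^j(X)$, and put $a=\dim X-2j$. Then
$\pi_{X\times\Pj^a}(xh^{a-i})$ is a nonzero rational multiple of
$\hat x_j$, and pushing $\hat x_j$ forward to $X$ gives $\pm x_j$.

\begin{stmt}{Proposition}\label{positive}
If $X$ is connected of dimension $2k$ and $x\in P^k(X)$ is motivated,
then $\int x^2\in\cA$ and $(-1)^k\,\nu(\int x^2)\ge0$.
\end{stmt}

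\pf For any polarized $Z$ we have
$\pi_{Z\times\Pj^e\times\Pj^e}(z\,v_e)=\pi_Z(z)\,v_e$. Multiplication by
$v_e$ is an algebraic correspondence with an algebraic left inverse. So
after replacing $x$ by some $xv_e$, we may assume that $k\ge1$ and that
all the varieties used to define $x$ have dimension $2k$. Inserting
identity correspondences, we can then write $x$ as a finite sum of words
$$\pi u_r\,\pi u_{r-1}\cdots\pi u_1(v)$$
of one length $r\ge2$. Here the $u_i$ are algebraic, and $v=v_k$ spans
$P^k(\Pj^k\times\Pj^k)$.

Form a graph with an initial vertex $\Pj^k\times\Pj^k$, a final vertex
$X$, and a separate path of length $r$ between them for each word. Apply
Lemma \ref{blocks} to the varieties at the vertices. Let $\Gamma$ have
the blocks $\pi u_i$ along the edges, their adjoints in the reverse
direction, and zero elsewhere. Multiply the blocks on the edges meeting
the final vertex by a rational parameter $\tau$. A walk of length $r$
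from the initial vertex can use such an edge only by going straight to
the end. Therefore
\begin{equation}\label{moment}
(v,\Gamma^{2r}v)=(\Gamma^rv,\Gamma^rv)
=\tau^2(x,x)+\text{a term independent of }\tau .
\end{equation}

Let $\Pi$ be the projection onto $v$. For $b\in\Q$ the operator
$\Gamma+b\Pi$ is real. Its characteristic polynomial is $p(z)-b\,q(z)$,
where
$$\frac{q(z)}{p(z)}=\sum_{j\ge0}\frac{(v,\Gamma^jv)}{(v,v)}\,z^{-j-1}.$$
Since $p$ is monic and $(v,v)$ is a positive rational, every
$(v,\Gamma^jv)$ lies in $\cA$. By continuity, $\nu p-b\,\nu q$ has only
real roots for every real $b$. Hence $g=\nu q/\nu p$ is holomorphic on
the upper half-plane and takes no nonzero real value there. Being open,
it takes no real value there at all. As $g(z)\sim1/z$ at infinity, it
maps the upper half-plane into the lower. A real rational function of
this kind is a sum $\sum w_i/(z-z_i)$ with $z_i$ real and $w_i>0$. Thus
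$\nu(v,\Gamma^{2r}v)\ge0$. Now (\ref{moment}) shows that $(x,x)\in\cA$,
and letting $\tau\to\infty$ gives $\nu(x,x)\ge0$. \fp

\begin{stmt}{Theorem}\label{HR}
To each variety $X$ one can attach a finite-dimensional graded real
vector space $H_\R(X)$, with a nondegenerate symmetric pairing, such
that

{\rm (a)} algebraic cycles have classes in $H_\R(X)$, and their pairing
is their intersection number;

{\rm (b)} algebraic correspondences modulo rational equivalence act,
compatibly with cycle classes, composition and transposition;

{\rm (c)} every polarization of $X$ is polarizing on $H_\R(X)$.
\end{stmt}

\pf Taking direct sums, we may assume $X$ connected. Split motivated
classes into their primitive components, and apply (\ref{hat}) and
Proposition \ref{positive}. This shows that $\int xy\in\cA$ for all
motivated $x,y$. Tensor the motivated classes with $\R$ over $\Q$, and
let $H_\R(X)$ be the quotient by the radical of $\nu(\int xy)$. It is
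finite-dimensional, since any minor of this pairing of size greater than
$\dim H(X)$ vanishes already in $\cA$.

A correspondence and its transpose both preserve motivated classes, so
they preserve the radical. This gives (a) and (b). For any polarization,
the motivated classes have an orthogonal Lefschetz decomposition. On the
primitive part of degree $j$, the form
$(-1)^j\nu(\int x^2\omega^{n-2j})$ is semidefinite by (\ref{hat}) and
Proposition \ref{positive}. Dividing by the radical makes it definite,
which gives (c). \fp

We continue to write the pairing on $H_\R(X)$ as an integral. A cycle
which is nonzero in $H(X)$ may well vanish in $H_\R(X)$, so the theorem
does not give the definiteness asserted by the Hodge standard
conjecture. Nothing below requires it.

\section{Normal crossings}\label{crossings}

\para{Configurations}
A {\em configuration} of dimension $n$ is a projective scheme $E$ over
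$\kappa$ with the following data. First, $E$ is a finite union of
varieties $E_i$ of dimension $n$, any $q$ of which meet
scheme-theoretically in a variety of dimension $n-q+1$, possibly empty.
Second, there are line bundles on $E$, with classes $\epsilon_j$,
restricting on $E_i$ to $\co(E_{ij})$ for $i\ne j$. Here
$E_{ij}=E_i\cap E_j$. Third, there are positive integers $m_i$ such that
$$L_0=-\sum m_i\epsilon_i$$
is nef. The example to think of is a divisor $\sum m_iE_i$ with strict
normal crossings in a regular scheme, having nef conormal bundle. By
Bertini's theorem, a general very ample divisor cuts out a configuration
of dimension $n-1$.

Put $W=\bigoplus_iH_\R(E_i)$ and $W'=\bigoplus_{i<j}H_\R(E_{ij})$, with
the pairings
$$Q=\sum m_i\int_{E_i},\qquad Q'=\sum m_im_j\int_{E_{ij}} .$$
Define $\rho:W\to W'$ and $\Delta:W\to W$ by
$$(\rho x)_{ij}=x_i|_{E_{ij}}-x_j|_{E_{ij}},\qquad
(\Delta x)_i=-m_i\epsilon_ix_i-\sum_{j\ne i}m_j\,\iota_*(x_j|_{E_{ij}}),$$
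where $\iota$ is the inclusion of $E_{ij}$ in $E_i$. In the example,
$-\Delta$ pushes forward to the ambient scheme, with multiplicities, and
restricts back.

The operator $\Delta$ has degree 1. It commutes with the classes of line
bundles on $E$, and with restriction to a general very ample divisor.
Substituting $-m_i\epsilon_i=L_0+\sum_{j\ne i}m_j\epsilon_j$ gives
\begin{equation}\label{zariski}
Q(x,\Delta y)=Q(x,L_0y)+Q'(\rho x,\rho y),
\end{equation}
so it is self-adjoint. Also
\begin{equation}\label{closed}
\rho\Delta=0 .
\end{equation}
Indeed, restrict either $(\Delta x)_a$ or $(\Delta x)_b$ to $E_{ab}$. In
both cases $x_j$ contributes $-m_j\epsilon_jx_j|_{E_{ab}}$ if
$j\in\{a,b\}$, and otherwise $-m_j$ times the push-forward of its
restriction to $E_{ab}\cap E_j$.

The point of this section is that $\Delta$ behaves like a nef divisor.

\begin{stmt}{Proposition}\label{glue}
If $L$ is a positive real combination of ample line bundles on $E$, and
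$s\ge0$, then $L+s\Delta$ is polarizing on $W$.
\end{stmt}

\pf Use induction on $n$, the case $n=0$ being clear. A single variety
is a configuration with $\epsilon=0$, so the inductive hypothesis shows
that $L$ is polarizing on $W'$.

Put $N=L+s\Delta$. Write the ample class $L+sL_0$ as $\sum c_aD_a$,
where $c_a>0$ and the $D_a$ are general very ample divisors, and let
$r_a$ be restriction to $D_a$. Suppose that $x\in W^j$, with $2j<n$, is
killed by $N^{n-2j}$. We have $r_aN=Nr_a$, and $\rho N=L\rho$ by
(\ref{closed}). So $r_ax$ is primitive for $N$, and $\rho x$ is
primitive for $L$. By (\ref{zariski}),
$$0=Q(x,N^{n-2j}x)=\sum_ac_a\,Q(r_ax,N^{n-1-2j}r_ax)
+s\,Q'(\rho x,L^{n-1-2j}\rho x).$$
By induction all the terms have the sign $(-1)^j$, and it follows that
$r_ax=0$. Then $D_ax=0$, so $x=0$ by Theorem \ref{HR}(c).

Thus $N^{n-2j}:W^j\to W^{n-j}$ is bijective for every $L$ and $s$. The
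forms on the primitive parts are then nondegenerate and vary
continuously, so their signatures are constant. They are definite of the
right sign when $L$ is rational and $s=0$, again by Theorem \ref{HR}(c).
\fp

\section{A local index theorem}\label{local}

Let $V$ be a complete discrete valuation ring with residue field
$\kappa$. Let $(T,\m)$ be the local ring of an integral $V$-scheme of
finite type at a closed point of its special fiber. Suppose that
$\dim T=n+1$, where $n=2k$. Let $Z\to\Spec T$ be the blow-up of an
$\m$-primary ideal. Let $E$ be an effective Cartier divisor whose
support is the closed fiber, such that $\co(-E)$ is generated by its
sections. Neither $T$ nor $Z$ need be regular, and $\co(-E)$ need not be
ample.

\begin{stmt}{Theorem}\label{index}
Let $\alpha,\alpha'\in K_0(Z)$ be unchanged by tensoring with $\co(E)$.
Then
$$\int_E\ch_j(\alpha)\ch_{n-j}(\alpha')=0\quad(j\ne k),\qquad
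(-1)^k\int_E\ch_k(\alpha)^2\ge0 .$$
\end{stmt}

\pf Write $L_0=c_1(\co(-E))$. The hypothesis gives
$(1-e^{L_0})\ch\alpha=0$, and hence
\begin{equation}\label{killed}
L_0\ch_j(\alpha)=0
\end{equation}
for every $j$, as an operator on rational Chow groups, and likewise for
$\alpha'$. Let $L_1$ be minus the exceptional divisor of the blow-up. It
is ample, and supported on the closed fiber. There are three steps.

\smallskip
{\em Passing to a configuration.} Write $\alpha$ and $\alpha'$ as
differences of vector bundles. There is a finite surjective morphism
$Z'\to Z$, with $Z'$ integral, over which these bundles have filtrations
with line bundle quotients. To find it, cut the fibered product of their
flag bundles by as many hypersurfaces as its relative dimension, as in
\cite{kv}. To contain a given positive-dimensional component of a fiber
imposes at least $d+1$ conditions on a hypersurface of degree $d$. So
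general hypersurfaces of large degree cut out a scheme finite over the
closed fiber of $Z$. Lift their equations to $T$. By semicontinuity the
intersection is finite over $Z$, and it meets every fiber. Let $Z'$ be a
component dominating $Z$. Note that $L_1$ is still ample on $Z'$.

By de Jong \cite[4.1, 6.5]{dj}, an integral separated scheme of finite
type over a field, or flat and of finite type over $V$, has a regular
projective alteration in which the inverse image of a given proper
closed subset lies in a divisor with strict normal crossings. Apply this
to a model of $Z'$ of finite type, and localize to obtain $Y\to Z'$. The
pull-back of $E$ is a divisor $\sum m_iE_i$ with strict normal
crossings. Its strata are regular and projective over $\kappa$, hence
smooth, so it is a configuration of dimension $n$. The integrals in the
statement are merely multiplied by the degree of $Y\to Z$.

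Form $W$ and $\Delta$ as in \S\ref{crossings}. The pull-back of $L_1$ is
$-\sum f_iE_i$ for certain integers $f_i$. Put $\phi=(f_i/m_i)\in W^0$.
The definition of $\Delta$ gives $\Delta1=L_0$ and $\Delta\phi=L_1$. So
by (\ref{killed}), the classes $a_j=\ch_j(\alpha)\in W^j$ satisfy
\begin{equation}\label{relations}
\Delta a_j=0,\qquad L_1a_j=\Delta\big(\ch_j(\alpha)\,\phi\big).
\end{equation}
The same holds for $a'_j=\ch_j(\alpha')$.

\smallskip
{\em Removing the effect of the alteration.} Choose $b$ such that
$bL_1\pm D$ are ample on $Z'$ for each line bundle quotient $D$ above.
Let the $N_i$ consist of $\Delta$, $L_1$, and all the $bL_1\pm D$. Let
$\eta$ be ample on $Y$. By Proposition \ref{glue}, Theorem \ref{cks}
applies. Let $G$ be the kernel of $\eta:\Gr_0\to\Gr_2$.

For degree reasons $W^0\subset F_0$ and $\eta W^0\subset W^1\subset
F_1$. The $N_i$ preserve $F$ and commute with $\eta$. So the subspace
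that they generate from $W^0$ lies in $F_0$ and maps to $G$, compatibly
with $Q$ and with the $N_i$. This subspace contains $a_j$ and
$\ch_j(\alpha)\phi$, since $\ch_j(\alpha)$ is a polynomial in the
classes $D$. It contains their counterparts for $\alpha'$ as well.

We may therefore work in $G$, where (\ref{relations}) still holds. The
gain is that every strictly positive combination of $L_1$ and $\Delta$
is polarizing on $G$, being a strictly positive combination of all the
$N_i$.

\smallskip
{\em The sign.} Apply Theorem \ref{cks} again, this time to $G$, with
$N=\Delta$ and $\eta=L_1$. From now on $F$ is the filtration of $\Delta$
on $G$. Since $\Delta a_j=0$, the class $a_j$ lies in the blocks ending
in degree $j$, so $a_j\in F_{2j-n}$. The class $L_1a_j$ lies in both the
kernel and the image of $\Delta$. It therefore lies in the blocks ending
in degree $j+1$ and starting in degree at most $j$, so
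$L_1a_j\in F_{2j-n+1}$. In other words, the image of $a_j$ in
$\Gr_{2j-n}$ is killed by $L_1$.

If $j<k$, this image vanishes by (\ref{cks})(b). Then $a_j$ lies in
$F_{2j-n-1}$, and is orthogonal to $a'_{n-j}\in F_{n-2j}$. The case
$j>k$ is symmetric. If $j=k$, the image lies in the kernel appearing in
(\ref{cks})(c). It is primitive there, being killed by $\Delta$. Hence
$(-1)^kQ(a_k,a_k)\ge0$. \fp

\section{The theta pairing as an intersection number}\label{graph}

This section proves the Main Theorem by constructing classes to which
Theorem \ref{index} applies. Throughout, $n=2k$.

\para{Reduction to finite type}\label{reduce}
Passing to even syzygies where necessary, we may assume that $M$ and $M'$
are maximal Cohen--Macaulay, and so locally free on the punctured
spectrum. These properties, and all lengths, are preserved by a flat
local extension whose closed fiber is a field. So we may assume that
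$R=S/(f)$, with $S$ complete and its residue field $\kappa$
algebraically closed. By Cohen's structure theorem,
$S=V[[x_1,\dots,x_n]]/(g)$, with $V$ as in \S\ref{local} and $g$ a
regular parameter.

Let $(A,B)$ and $(A',B')$ be factorizations for $M$ and $M'$. They are
contractible at every non-maximal prime. Hence there is a system of
parameters $y_1,\dots,y_{n-1}$ of $R$, each of which is null-homotopic
on both of them.

Let $C$ be the periodic complex in (\ref{lengths}). Its homology is
\begin{equation}\label{truncate}
H(C)\cong\im\big(H(C/(y_1^2,\dots,y_{n-1}^2))\to
H(C/(y_1,\dots,y_{n-1}))\big).
\end{equation}
Indeed, for a single regular null-homotopic element $y$ there is an
exact sequence $0\to H(C)\to H(C/y)\to H(C)[1]\to0$, and another for
$y^2$. The map between their last terms is multiplication by $y$, which
is zero. The $y_i$ form a regular sequence on $M'$, so this may be
applied to each in turn.

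Now $g$, $f$, the $y_i$, the four matrices and the homotopies, with some
auxiliary coefficients, solve a finite system of polynomial equations in
$V[[x]]$. By Artin's theorem \cite[1.10]{artin}, the solution can be
approximated to any order in the henselization of $V[x]$ at the closed
point. In a close approximation $g$ remains a regular parameter. The
ideals $(g,f,y_i)$ and $(g,f,y_i^2)$, which have finite colength, are
unchanged by Nakayama's lemma, and so are the matrices modulo them. By
(\ref{truncate}), the numbers $\theta(M,M')$ and $\theta(M,M'^*)$ are
unchanged. The homotopies ensure that the new modules are again locally
free on the punctured spectrum. When $M=M'$ we use a single
factorization for both.

We may therefore assume that $S$ is essentially of finite type over $V$,
with residue field $\kappa$.

\para{Two bundles that agree on a divisor}
Let $(T,\m)$ be the local ring of $S[u,v]/(f-uv)$ at the origin. It is a
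domain of dimension $n+1$. Let $T^\circ$ be its punctured spectrum, and
put $t=u-v$. If $A$ has size $r$, define quotients of $T^{2r}$ by
$$K=\coker\begin{pmatrix}A&u\\v&B\end{pmatrix},\qquad
K^\sigma=\coker\begin{pmatrix}A&v\\u&B\end{pmatrix}.$$
They are locally free of rank $r$ on $T^\circ$. This is clear where $u$
or $v$ is invertible, and elsewhere $(A,B)$ is a sum of copies of
$(1,f)$ and $(f,1)$. Modulo $t$ they are the same quotient. Define $K'$
and $K'^\sigma$ from $(A',B')$ in the same way.

The four quotients give a morphism from $T^\circ$ to a product of
Grassmannians over $T$. Let $Z_0$ be the closure of its image. On $Z_0$
they extend to quotient bundles $\cK,\cK^\sigma,\cK',\cK'^\sigma$. Let
$\mathcal I$ be the ideal of the subscheme where $\cK=\cK^\sigma$ and
$\cK'=\cK'^\sigma$. It is contained in $(t)$ over $T^\circ$, so
$\m^c\mathcal I\subset(t)$ for some $c\ge1$. Put $J=(t)+\m^c$.

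By \cite[5.7.12]{rg}, there is a blow-up $Z$ of an $\m$-primary ideal
which dominates both $Z_0$ and the blow-up of $J$. Write
$$J\co_Z=\co(-E),\qquad\operatorname{div}t=E+H .$$
Then $Z$ and $E$ are as in \S\ref{local}. Since $J\mathcal I\subset(t)$,
we have $\mathcal I\co_Z\subset\co(-H)$. Thus $\cK$ and $\cK^\sigma$
agree on the scheme $H$, as do $\cK'$ and $\cK'^\sigma$. It follows that
$$\alpha=[\cK]-[\cK^\sigma],\qquad\alpha'=[\cK']-[\cK'^\sigma]$$
are killed by $[\co_H]=1-[\co(E)]$, which is the hypothesis of Theorem
\ref{index}.

For a coherent sheaf $\cF$ on $Z$, put
$$\langle\cF\rangle=\chi(\alpha\otimes\cF\otimes^{\mathbf L}\co_E),$$
where $\chi$ is the alternating sum of the lengths of the cohomology. If
$\cF$ is supported on the closed fiber, this equals
$\chi(\alpha\,(1-[\co(-E)])\,\cF)=0$. So it depends only on the class of
$\cF$ in $G_0(T^\circ)$. In particular it is defined for $T$-modules.

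\begin{stmt}{Lemma}\label{torsion}
If $F$ is a $T$-module with $F[t]=0$, then
$$\langle F\rangle=\len\,(K^\sigma\otimes F)[t]-\len\,(K\otimes F)[t].$$
\end{stmt}

\pf Let $\cF$ be the pull-back of $F$ to $Z$, modulo its $t$-power
torsion. Put $\cG=\cK\otimes\cF$ and $P=K\otimes F$, and consider the
natural maps
$$P\otimes^{\mathbf L}T/t\longrightarrow R\Gamma(\cG/t\cG)
\longrightarrow R\Gamma(\cG|_H).$$
The cone of $P\to R\Gamma(\cG)$ has cohomology of finite length. So the
cone of the first map, which is its derived reduction modulo $t$, has
Euler characteristic zero. The cone of the second has Euler
characteristic $-\chi(\cG(-H)|_E)$. The composite also factors through
$P/tP$, and comparing the two factorizations gives
$$-\chi(\cG(-H)|_E)=\len P[t]
+\chi\big(\operatorname{cone}(P/tP\to R\Gamma(\cG|_H))\big).$$
The last term is the same for $K^\sigma$ as for $K$, since the quotients
agree modulo $t$ and on $H$. Subtract the two equations, and use
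$\alpha(-H)=\alpha$. \fp

\begin{stmt}{Proposition}\label{formula}
If $\gamma\in K_0(Z)$ restricts to $[K']-[K'^\sigma]$ on $T^\circ$, then
$$\int_E\ch(\alpha)\ch(\gamma)=2\,\theta(M,M').$$
\end{stmt}

\pf Let $F_v$ be the polynomial module $M'\otimes_RR[v]$ localized at
the origin, with $u$ acting by zero. Define $F_u$ symmetrically. The
last $r$ generators of $K'$ span a free submodule with quotient $F_v$,
and those of $K'^\sigma$ span a free submodule with quotient $F_u$.
Hence $\langle\gamma\rangle=\langle F_v\rangle-\langle F_u\rangle$.

Let $A$ and $B$ act on $M'^r$. The module $K\otimes F_v$ is the cokernel
of $(x,y)\mapsto(Ax,\,vx+By)$. So it is an extension of a module without
$v$-torsion by
$$(\coker B\otimes R[v])\,\big/\,v\big((\ker A/\im B)\otimes R[v]\big),$$
localized at the origin. Its $v$-torsion is therefore $\ker A/\im B$. In
the same way the $v$-torsion of $K^\sigma\otimes F_v$ is $\ker B/\im A$.
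By Lemma \ref{torsion} and (\ref{lengths}),
$\langle F_v\rangle=\theta(M,M')$. Exchanging $u$ and $v$ gives
$\langle F_u\rangle=-\theta(M,M')$. Thus
$\langle\gamma\rangle=2\theta(M,M')$.

It remains to apply the Riemann--Roch theorem
\cite[\S\S18.3, 20.1]{ful}, over the regular base $S[u,v]$ localized at
the origin. With $\tau$ the Riemann--Roch map, it gives
$$\langle\gamma\rangle=\int\ch(\alpha)\ch(\gamma)\,
\frac{1-e^{-E}}{E}\cap\big(E\cdot\tau(\co_Z)\big).$$
Since $T^\circ$ is a hypersurface with trivial normal bundle,
$\tau(\co_Z)-[Z]$ is supported on the closed fiber. There, intersecting
with $E$ is multiplication by $-L_0$. By (\ref{killed}), every term
involving $L_0$ vanishes, and what is left is
$\int_E\ch(\alpha)\ch(\gamma)$. \fp

\para{Proof of the Main Theorem}
Make the reduction (\ref{reduce}), and take $\gamma=\alpha'$ in
Proposition \ref{formula}. By the first assertion of Theorem
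\ref{index},
$$2\,\theta(M,M')=\int_E\ch_k(\alpha)\ch_k(\alpha').$$
For $M'=M$, the second assertion gives (1).

For (2), transpose $A'$ and $B'$. This replaces the matrix defining $K'$
by the transpose of the one defining $K'^\sigma$, and vice versa. These
matrices belong to factorizations of $f-uv$, so transposing them
dualizes their cokernels. Proposition \ref{formula} therefore applies to
$M'^*$ with $\gamma=-\alpha'^\vee$. This class is also unchanged by
tensoring with $\co(E)$, and
$\ch_k(-\alpha'^\vee)=(-1)^{k+1}\ch_k(\alpha')$. \fp

\para{Remark}
The simplest case shows where the factor 2 comes from. Let $f=xy$ and
$M=R/(x)$, so that $k=1$ and $\theta(M,M)=-1$. Then $T$ is the threefold
node $xy=uv$, and $t$ presents it as a smoothing of a surface node. The
class $\ch_1(\alpha)$ plays the part of the vanishing cycle, whose
square is $-2$.

\end{document}
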